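# A differentiable sphere theorem for the Yamabe invariant in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed oriented four-manifold with $b_1=0$ whose Yamabe invariant is sufficiently close to that of $S^4$ is diffeomorphic to $S^4$. No curvature bound or equation is assumed. In particular, the Yamabe invariant of $S^2\times S^2$ is strictly smaller than that of $S^4$, and the Yamabe invariant distinguishes the standard $S^4$ from every other simply connected smooth four-manifold.

## 1. Introduction

All manifolds are connected unless they arise as hypersurfaces. The Yamabe constant and Yamabe invariant of a closed four-manifold are
$$Y(M,[g])=\inf_{v\neq0}\frac{\int(6|\nabla v|^2+Rv^2)}{\|v\|_{4}^2},\qquad \sigma(M)=\sup_{[g]}Y(M,[g]).$$
Aubin [A] and Schoen [S] proved that $Y(M,[g])\le Y_*:=8\sqrt6\,\pi$, with equality only for the round conformal sphere. We prove that the topological conclusion is stable.

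**Theorem A.** *There is $\varepsilon_0>0$ such that every closed oriented smooth four-manifold $M$ with $b_1(M)=0$ and $\sigma(M)>Y_*-\varepsilon_0$ is diffeomorphic to $S^4$.*

The hypothesis on $b_1$ cannot be dropped, since $\sigma(S^1\times S^3)=Y_*$ [Ko]. The constant $\varepsilon_0$ comes from compactness arguments and is not explicit.

**Corollary B.** *Every closed simply connected smooth four-manifold other than the standard $S^4$ has $\sigma\le Y_*-\varepsilon_0$. This includes $S^2\times S^2$, every nontrivial connected sum of copies of $S^2\times S^2$, $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$, and any exotic four-sphere.*

Let $E$ be the trace-free Ricci tensor and $\sigma_2=\frac1{24}R^2-\frac12|E|^2$. Chang, Qing and Yang [CQY] asked for a sphere theorem comparing the conformal invariant $\int\sigma_2$ directly with its spherical value $16\pi^2$.

**Corollary C.** *There is $\varepsilon>0$ such that a closed four-manifold with $Y(M,[g])>0$ and $\int\sigma_2>(1-\varepsilon)16\pi^2$ is diffeomorphic to $S^4$.*

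*Proof.* Evaluating on a Yamabe metric gives $24\int\sigma_2\le Y^2\le Y_*^2=24\cdot16\pi^2$. So $Y$ is close to $Y_*$. For $\varepsilon<\frac12$, the same inequality excludes double covers, so $M$ is orientable. Finally, $b_1=0$ by Gursky [Gu]. ∎

**Previous results.** In dimension three, a sharp gap is due to Bray and Neves [BN], with extensions in [AN] and the recent preprint [Lo]. In dimension four, LeBrun [Le] proved $\sigma(\mathbb{CP}^2)=12\sqrt2\,\pi$. Gursky and LeBrun [GL] proved $\sigma<Y_*$ for $k\,\mathbb{CP}^2\#m(S^1\times S^3)$ with $1\le k\le3$. To my knowledge, the strict inequality was open for $S^2\times S^2$, and no uniform gap was known.

Existing conformal sphere theorems need more information on the curvature. Chang, Gursky and Yang [CGY] assume that $\int\sigma_2$ dominates the Weyl energy. The gap theorem of [CQY] concludes that the metric is conformally round, but assumes Bach-flatness and a bound on the Weyl energy. Li, Qing and Shi [LQS] removed the latter bound. Lai [La] treats metrics that are not Bach-flat, assuming bounded Euler characteristic and small $\int|E|^2$.

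**Method.** We run Ricci flow locally from the scalar-flat conformal blow-up of $M$. As $Y\to Y_*$, the initial metrics converge only in $L^p$. The limit is nevertheless flat to order $o(r)$ along a sequence of scales at almost every point. In dimension four this is just enough to prove that it is smooth and conformally flat (§§2–5). We then smooth the whole manifold at a variable scale (§6). If the flow develops definite curvature anywhere, the Chern–Gauss–Bonnet formula contradicts $b_1=0$ (§7).

Below, $c,C$ denote positive constants independent of the manifold, and $\square=\partial_t-\Delta$.

## 2. A comparison inequality

Write $|dF|$ for the Hilbert–Schmidt norm and $\|dF\|_1$ for the trace norm.

**Proposition 2.1.** *Let $(M^4,g)$ be closed and oriented, and let $F:M\to S^4$ be a smooth map of nonzero degree. Then the first eigenvalue of $-6\Delta+R-3|dF|^2$ is nonpositive.*

This is an inequality of Llarull–Listing type. It reduces to a scalar–mean curvature comparison, of the kind recently proved without a spin assumption by Wang, Wang, Xie and Zhu [WWXZ]. We give a short proof in the dimension needed, using Gromov's iterated $\mu$-bubbles [Gr].

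*Proof.* Suppose the eigenvalue is positive. After a conformal change, $R>3|dF|^2$. Choose a smooth function $b>2|dF|\ge\|dF\|_1$ with $R>\frac34b^2$.

*Step 1: a manifold with boundary.* At each point of $M$, the infimum of $\int_0^T(\frac{16}3w'^2+Rw^2)$ over $w(0)=1$ tends to $4\sqrt{R/3}>2b$ as $T\to\infty$. Let $X=M\times[0,T]$ with $T$ large. Keep $F$ and $b$ on $M\times\{0\}$. On $M\times\{T\}$, take $F$ constant and $b$ a small positive constant. Then
$$\int_X\left(\tfrac{16}3|\nabla w|^2+Rw^2\right)-2\int_{\partial X}bw^2$$
is positive definite. Multiply the product metric by $w^{4/3}$, where $w>0$ is the first eigenfunction. The new metric has $R>0$, and its boundary has mean curvature $H>\|dF\|_1$.

*Step 2: a weight.* Enlarge $X$ by a thin collar $0\le s\le2l$, where $s$ is the distance from the old boundary, and extend $F$ independently of $s$. We may assume $R>0$, and $H-\|dF\|_1\ge c_0>0$ on the level sets of $s$.

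Let $\psi(s)$ be smooth and nondecreasing, zero for $s\le 0$, and equal to a large constant $m$ for $s\ge l$. Put $f=\int_0^s\psi$, $\Phi=\psi F\in\mathbb R^5$, and $R^f=R+2\Delta f-|\nabla f|^2$. Then
$$R^f+|\Phi|^2-2\|d\Phi\|_1\ge R+2c_0\psi .$$

Let $\Psi=\lambda(s)F$, where $\lambda\ge0$ vanishes for $s\le l$ and equals $10$ near $\partial X$. Put $\Lambda=\max|d\Psi|$. There are smooth odd nondecreasing functions $E_j$ with $2\Lambda E_j'\le E_j^2+\pi^2\Lambda^2$ and $E_j(1)$ arbitrarily large: truncate $\pi\Lambda\tan(\pi x/2)$. Set $h_j=\Phi_j+E_j(\Psi_j)$ for $1\le j\le5$. The two summands have the same sign. If $2c_0m>5\pi^2\Lambda^2$, then for every such choice of the $E_j$,
$$R^f+|h|^2-2\|dh\|_1>0\quad\text{on }X.\tag{2.1}$$

*Step 3: slicing.* Extend the metric, $f$, $\Phi$ and $\Psi$ smoothly to the double $\Sigma_0$ of $X$, and put $f_0=f$. Inductively, let $\Omega_j\subset\Sigma_{j-1}$ minimize
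$$\int_{\partial\Omega}e^{-f_{j-1}}-\int_\Omega h_je^{-f_{j-1}}.$$
Then $\Sigma_j=\partial\Omega_j$ is smooth. Denote its outer normal by $\nu_j$.

We choose $E_j(1)$ so large that
$$\{\Psi_j\ge2\}\subset\Omega_j\subset\{\Psi_j>-2\}\quad\text{in }\Sigma_{j-1}.\tag{2.2}$$
This is possible because, on a small ball of radius $r$, the field $\nabla(\mathrm{dist}^2)/2r$ has weighted divergence $O(1/r)$. If $h_j\gg1/r$ there, adding the ball lowers the functional unless it is already contained in $\Omega_j$. The same applies to the complement.

Let $\varphi_j>0$ be a first eigenfunction of the stability operator on each component of $\Sigma_j$, and put $f_j=f_{j-1}-\log\varphi_j$. The second variation formula and the Gauss equation give
$$R^{f_j}_{\Sigma_j}\ge R^{f_{j-1}}_{\Sigma_{j-1}}+h_j^2+2\partial_{\nu_j}h_j.\tag{2.3}$$

The map $(\Psi_{j+1},\dots,\Psi_5)$ has nonzero degree over $0$ on $\Sigma_j\cap X$. This holds for $j=0$. For the inductive step, take a regular fibre of this map in $\Sigma_{j-1}\cap X$ over a point near $0$. It is a one-manifold whose endpoints have $|\Psi_j|>2$. By (2.2), it has the same intersection number, up to sign, with $\Sigma_j$ as with $\{\Psi_j=0\}$.

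Hence $\Sigma_5\cap X$ contains a point. There $R^{f_5}_{\Sigma_5}=0$ and $\nu_1,\dots,\nu_5$ are orthonormal. Summing (2.3) contradicts (2.1). ∎

## 3. Local Ricci flows

From now on $M$ is closed and oriented, and $Y=Y(M,[g_M])\ge Y_*/2$. Fix $p\in M$, let $G_p$ be the Green function of the conformal Laplacian, and put
$$N=M\setminus\{p\},\qquad g=G_p^2\,g_M .$$
Then $g$ is scalar-flat. In suitable inverted coordinates at $p$, we have $g=\delta+O(|x|^{-2})$ with two derivatives [LP].

For a metric $\gamma$ write $\mathcal D_\gamma(v)=6\int|\nabla v|^2dv_\gamma$ and $Q_\gamma(v)=\mathcal D_\gamma(v)+\int R_\gamma v^2dv_\gamma$. A second subscript restricts the domain of integration. Conformal invariance identifies $H^1(M)$ with the completion of $C_c^\infty(N)$ under $\mathcal D_g$, and gives
$$Y\|v\|_4^2\le\mathcal D_g(v).\tag{3.1}$$

Fix a small universal constant $\eta>0$. A **window of scale $r$ at $x$** is a smooth Ricci flow on $U\times[0,r^2]$, with $U\subset N$ open, such that
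$$g(0)=g,\qquad|\mathrm{Rm}|\le\eta/t,\qquad B_{g(r^2)}(x,4r)\Subset U .$$

**Theorem 3.1.** *There is $C_0$ with the following property. For each $\theta\in(0,1)$ there is $\varepsilon>0$ such that, if $Y>Y_*-\varepsilon$, every window of scale $r$ at $x$ satisfies $\operatorname{inj}_{g(r^2)}(x)\ge r/C_0$ and*
$$|\nabla^k\mathrm{Rm}|(x,t)\le C_0r^{-2-k}\quad(0\le k\le4),\qquad(|W|+|R|)(x,t)\le C_0\,t\,r^{-4}$$
*for $\theta r^2\le t\le r^2$.*

The proof occupies §§3–5. Consider a window of scale $1$ and write $B_a=B_{g(1)}(x,a)$. Put $\kappa=1/100$. For small $\eta$,
$$(t/t')^\kappa g(t')\le g(t)\le(t'/t)^\kappa g(t')\quad(t\le t'),\qquad t|R|\le\kappa.\tag{3.2}$$
Shi's estimates [Sh] give $|\nabla^k\mathrm{Rm}|\le C_kt^{-1-k/2}$ on each $B_a$ with $a<4$.

We use time-independent cutoffs with two bounded derivatives for $g(1)$. Their construction needs only the curvature bound. Since $\partial_t\Gamma=O(|\nabla\mathrm{Ric}|)$, they satisfy $|\nabla\chi|^2+|\nabla^2\chi|\le Ct^{-3/5}$ at time $t$. Put
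$$e^2=|\mathrm{Ric}|^2+t|\nabla\mathrm{Ric}|^2+t^2|\nabla^2\mathrm{Ric}|^2 .$$

**Lemma 3.2.** *For every $n\ge1$ there is $A_n$ such that $P=R+A_nt^n$ satisfies, on $B_3$,*
$$P\ge t^n+t|\mathrm{Ric}|^2+ct^2|\nabla\mathrm{Ric}|^2,\qquad|\nabla P|\le C_nt^{-3/5}P .$$

*Proof.* We use a local maximum principle in the spirit of [LTa]. Suppose $f$ is continuous up to $t=0$, with $f(\cdot,0)\le0$, $\square f\le0$ and $f\le Ct^{-a}$. For $m\ge10a$ large, the function $H(t)=\max(\chi^mf)_+$ satisfies
$$H'\le C_mt^{-3/5-2a/m}H^{1-2/m}.$$
Hence $H\le C_mt^{m/10}$. Thus $f\le C_nt^n$ on any smaller ball, for every $n$.

Let $S=t|\mathrm{Ric}|^2+c_1t^2|\nabla\mathrm{Ric}|^2$. The standard evolution equations give $\square R=2|\mathrm{Ric}|^2$ and
$$\square(t|\mathrm{Ric}|^2)\le\tfrac32|\mathrm{Ric}|^2-2t|\nabla\mathrm{Ric}|^2,$$
$$\square(t^2|\nabla\mathrm{Ric}|^2)\le-2t^2|\nabla^2\mathrm{Ric}|^2+C(t|\nabla\mathrm{Ric}|^2+|\mathrm{Ric}|^2).$$
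For small $c_1$ it follows that
$$\square(R-S)\ge ce^2.\tag{3.3}$$
The maximum principle applied to $S-R$ lets us choose $A_n$ with $P\ge S+t^n$.

Bochner's formula gives
$$\square\frac{|\nabla P|^2}P\le\frac{8|\mathrm{Ric}||\nabla\mathrm{Ric}||\nabla P|}{P}-\frac{2|\mathrm{Ric}|^2|\nabla P|^2}{P^2}\le8|\nabla\mathrm{Ric}|^2 .$$
Let $\beta=1/(5n+5)$. Since $tP\le C_n$, we have $\square P^{1-\beta}\ge c_nt^\beta(|\mathrm{Ric}|^2+|\nabla P|^2/P)$. Therefore
$$f=t^{1+\beta}\left(|\nabla P|^2/P+4|\mathrm{Ric}|^2\right)-C_nP^{1-\beta}$$
is a subsolution when $C_n$ is large. It tends to zero as $t\to0$, because $|\nabla P|^2/P$ is locally bounded for smooth $P\ge0$. It is bounded by a power of $1/t$, because $P\ge t^n$. Hence $f\le C_nt^n\le C_nP^{1-\beta}$, and
$$|\nabla P|^2/P^2\le C_nt^{-1-\beta}P^{-\beta}\le C_nt^{-6/5}.\qquad∎$$

Define $K=\exp\left(2\int_0^1|\mathrm{Ric}|\,dt\right)$, so that $K^{-1}g(1)\le g(t)\le Kg(1)$ for all $t\in[0,1]$. The $L^p$ control in the next lemma is modelled on [LNN].

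**Lemma 3.3.** *We have $\operatorname{inj}_{g(1)}\ge c$ on $B_1$. On $B_2$, with the measure $dv_{g(1)}$,*
$$\int K^{100}\le C,\qquad\int_0^s\|\mathrm{Ric}\|_1\,dt\le Cs^{1/3},\qquad\int_0^1\|e\|_{9/5}^2\,dt\le C .$$

*Proof.* Take $n=1$, and let $v_0=\operatorname{vol}_{g(1)}B_3$. Let $\chi$ be supported in $B_3$ and equal to $1$ on $B_{5/2}$. Since $P\chi^{20}\le t^{-1/10}P\chi^{22}+C$, the integral $I=\int P\chi^{22}dv_{g(t)}$ satisfies
$$I'\ge-(\kappa/t+Ct^{-7/10})I-Cv_0t^{-7/10}.$$
Integrating backward from $t=1$ gives $I\le Cv_0t^{-\kappa}$.

Since $R\ge-C$, we have $dv_{g(1)}\le C\,dv_{g(t)}$. Lemma 3.2 now gives $\int_0^s\|\mathrm{Ric}\|_1dt\le Cv_0s^{1/3}$. Also
$$\log K\le C\eta\log(1/s)+2\int_0^s|\mathrm{Ric}|\,dt .$$
Thus $\operatorname{vol}\{K>3s^{-C\eta}\}\le Cv_0s^{1/3}$, and $\int K^{100}\le Cv_0$ if $\eta$ is small.

Apply (3.1) to a cutoff equal to $1$ on $B_1$ and supported in $B_2$. With Bishop–Gromov comparison, this gives $cv_0^{1/2}\le C\int K^3\le Cv_0$. So $v_0\ge c$, and [CGT] bounds the injectivity radius.

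Finally let $P_1=P-S$ and $J=\int P_1^{9/10}\chi\,dv_{g(t)}$, now with $\chi$ supported in $B_{5/2}$ and equal to $1$ on $B_2$. By (3.3) and the bound on $I$,
$$J'\ge c\int P_1^{-1/10}e^2\chi\,dv_{g(t)}-Ct^{-9/10-\kappa}.$$
Hence $\sup J$ and $\iint P_1^{-1/10}e^2\chi$ are bounded. Conclude with Hölder's inequality,
$$\|e\|_{9/5}^2\le\Big(\int P_1^{-1/10}e^2\Big)\Big(\int P_1^{9/10}\Big)^{1/9}.\qquad∎$$

Take normal coordinates for $g(1)$ at $x$. Dilate them by a universal factor so that the coordinate balls $D_a$, $a\le5$, lie in $B_{1/2}$ and $g(1)$ is uniformly controlled on them. We record two consequences of Lemma 3.3.

*Poincaré inequalities.* Let $\langle\phi\rangle$ be the Euclidean mean of $\phi$ over $\partial D_2$. If $K^{-1}g(1)\le\gamma\le Kg(1)$, Hölder's inequality gives
$$\|\phi-\langle\phi\rangle\|^2_{W^{1,7/4}(A)}\le C\mathcal D_{\gamma,A}(\phi),\qquad A=D_2\ \text{ or }\ D_3\setminus D_2.\tag{3.4}$$
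The space $W^{1,7/4}$ embeds compactly in $L^3$. Interpolate between $\phi$ and the constant $\langle\phi\rangle$ across $D_3\setminus D_2$, and apply (3.1). This gives
$$\langle\phi\rangle^2+\|\phi\|^2_{L^4(N\setminus D_3)}\le C\mathcal D_{g,N\setminus D_2}(\phi).\tag{3.5}$$

*Harnack inequality.* In dimension four, Trudinger's Harnack inequality [T] holds for $\partial_a(a^{ab}\partial_bu)=0$ with a constant depending only on $\|a\|_5$ and $\|a^{-1}\|_5$. It therefore holds uniformly for positive $g$-harmonic functions in the chart.

Every $y\in D_4$ is the centre of a window of each scale $r\le c$. Denote its coordinate balls by $D_a(y,r)$. By (3.2), $D_4(y,\lambda r)\subset D_1(y,r)$ for a universal $\lambda>0$, and $D_1(y,r)$ contains a Euclidean ball of radius $cr^{1+\kappa}$. Iterating the Harnack inequality gives a universal $\alpha\in(0,1)$ such that bounded $g$-harmonic functions satisfy the interior estimate
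$$\operatorname{osc}_{D_3(y,r)}u\le Cr^\alpha\sup|u|.\tag{3.6}$$

## 4. Limits with maximal Yamabe constant

Take windows of scale $1$ in manifolds $(N_i,g_i)$ with $Y_i\to Y_*$. After passing to a subsequence, the flows converge smoothly on $D_4\times(0,1]$ to a Ricci flow $g(t)$. Lemmas 3.2 and 3.3 pass to the limit. By Lemma 3.3, $g_0=\lim_{t\to0}g(t)$ exists almost everywhere, and $g_i^{\pm1}\to g_0^{\pm1}$ in $L^{50}$.

Let $G_i$ be the Green function of $-6\Delta$ on $N_i$. The identity $\mathcal D(\min(G_i,a))=a$ and (3.1) give $\operatorname{vol}\{G_i>a\}\le Ca^{-2}$. Also $\mathcal D(G_i,\chi)=1$ when $\chi$ is a cutoff equal to $1$ near the pole. The Harnack and Caccioppoli inequalities then give $c\le G_i\le C$ locally off the diagonal.

By (3.6), we may assume $G_i\to G$ locally uniformly off the diagonal of $D_4\times D_4$. Each $G(o,\cdot)$ is weakly $g_0$-harmonic away from $o$ and has unit flux at $o$.

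**Lemma 4.1.** *For almost every $o\in D_4$ there are, along a subsequence, numbers $\mu_i\to0$ and smooth maps $F_i:M_i\to S^4$ of degree $\pm1$, constant outside balls shrinking to $o$, such that $V_i=3|dF_i|^2$ satisfies*
$$\|V_i\|_{L^2(g_i)}\le(1+o(\mu_i^2))Y_i,\qquad\|V_i\|_{L^4(g_i)}=O(\mu_i^{-1}).$$

We call such points $o$ **good**.

*Proof.* All norms are local. We have $|\Gamma|\le CK^{3/2}t^{-1/2}$, and so $|\partial_t\partial\Gamma|+|\partial_t(\Gamma\otimes\Gamma)|\le CK^3e/t$. Consequently
$$|g_0-g(t)|\le CK\int_0^te\,ds,\qquad|\partial^2g(t)|\le CK^4\Big(1+\int_t^1e\,\frac{ds}s\Big).$$
Lemma 3.3 and Hölder's inequality give
$$\|g_0-g(t)\|_{3/2}+t\|\partial^2g(t)\|_{3/2}=o(\sqrt t).\tag{4.1}$$

We turn this into affine approximation, as in [Do]. With $\ell$ ranging over affine matrix-valued functions, set
$$a_r(x)=\inf_\ell\operatorname*{avg}_{B(x,2r)}|g_0-\ell|,\qquad b_r(x)=r^{-1}\inf_\ell\Big(\operatorname*{avg}_{B(x,r)}|g_0-\ell|^{9/4}\Big)^{4/9}.$$
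By (4.1) and Poincaré's inequality, $\|a_r\|_{3/2}=o(r)$.

Let $\varphi_s$ be an even mollifier at scale $s$, and put $\delta_s=g_0*(\varphi_{s/2}-\varphi_s)$. Then $|\delta_s(y)|\le Ca_s(x)$ whenever $|x-y|\le s$. Interpolating between $L^{3/2}$ and $L^\infty$ gives, for $s\le r$,
$$\Big(\operatorname*{avg}_{B(x,r)}|\delta_s|^{9/4}\Big)^{4/9}\le C(r/s)^{8/9}\Big(\operatorname*{avg}_{B(x,2r)}a_s^{3/2}\Big)^{2/3}.$$
Moreover, $g_0*\varphi_r$ is within $Ca_r(x)$ of an affine function on $B(x,r)$. Since $8/9<1$, summing over dyadic $s\le r$ shows that $\|b_r\|_{3/2}\to0$.

Hence there is a sequence of dyadic $\mu\to0$ such that, for almost every $o$,
$$\beta_\mu:=\sum_{r\ge\mu}(\mu/r)^{1/2}b_r(o)\to0,\qquad\sum_{r\ge\mu}b_r(o)=O(\mu^{-1/10}).$$
The sums run over dyadic $r$ up to a fixed small radius. We also require that $o$ be a Lebesgue point of $g_0$, with $g_0(o)$ positive definite, and that the maximal function of $K^{36}$ be finite at $o$. Constants in the rest of this proof may depend on $o$.

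Let $\ell_\mu$ realize $b_\mu(o)$. Comparing minimizers at consecutive scales gives $|\partial\ell_\mu|\le C\mu^{-1/10}$ and
$$\Big(\operatorname*{avg}_{B(o,r)}|g_0-\ell_\mu|^{9/4}\Big)^{4/9}\le Cr(r/\mu)^{1/2}\beta_\mu\qquad(r\ge\mu).$$
Also $\ell_\mu(o)\to g_0(o)$. A linear and a quadratic change of variables give coordinates $\xi$ centred at $o$, uniformly bi-Lipschitz to the old ones on $|\xi|\le2\mu^{1/3}$, in which $\ell_\mu=\delta+O(\mu^{-1/5}|\xi|^2)$.

On $|\xi|\le\mu^{1/3}$, let $F$ be inverse stereographic projection with conformal factor $U=2\mu/(\mu^2+|\xi|^2)$. On $\mu^{1/3}\le|\xi|\le2\mu^{1/3}$, contract it to the pole with $|\partial F|\le C\mu^{1/3}$.

On the inner ball, $|dF|^4dv_{g_0}=\Theta(g_0)U^4d\xi$, where $\Theta(\gamma)=(\operatorname{tr}\gamma^{-1})^2\sqrt{\det\gamma}$. The identity matrix is a critical point of $\Theta$, so
$$\Theta(g_0)\le16+CK^4|g_0-\delta|^2.$$
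Hölder's inequality on dyadic annuli gives
$$\int|dF|^4dv_{g_0}\le16\operatorname{vol}(S^4)+C\beta_\mu^2\sum_{r\ge\mu}\frac{\mu^3}{r}+O(\mu^{8/3})=\tfrac19Y_*^2+o(\mu^2).$$
Similarly, $\int|dF|^8dv_{g_0}\le C\mu^{-4}$. For fixed $\mu$, the corresponding integrals for $g_i$ converge to these. A diagonal choice finishes the proof. ∎

The next lemma says that no local perturbation increases the energy of the Green function. It plays the role of the perturbation step in the rigidity case of the positive mass theorem.

Fix a good point $o$ and put $u=G(o,\cdot)$. Take a smaller window whose chart has closure in $D_4\setminus\{o\}$. Rescale it to scale $1$, and reuse the notation $D_a$, $P$, $g(t)$ for it. Fix two cutoffs:

- $\zeta$ is supported in $D_1$ and equals $1$ on $D_{1/2}$;
- $\chi$ is supported in $D_2$ and equals $1$ near $\overline{D_1}$.

For small $s>0$, define
$$\tau=s\zeta^{20},\qquad\bar g(y)=g(y,\tau(y)),\qquad\Lambda_u(\phi)=6\int\langle u\nabla\phi-\phi\nabla u,\nabla\chi\rangle\,dv_{g_0}.$$
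Since $u$ is harmonic, $\Lambda_u(\phi)=\mathcal D_{g_0}(\phi,\chi u)$ for smooth $\phi$, and $\mathcal D_{g_0}(\chi u)=6\int u^2|\nabla\chi|^2$.

For a smooth symmetric tensor $q$ compactly supported in $D_{1/2}$, put $J_q=Q_{g(s)+q}-Q_{g(s)}$. Call $q$ *small* if $g(s)+q$ is a metric and $|J_q(\phi)|\le c_*\|\phi\|^2_{H^1(D_{1/2},g(s))}$ for all $\phi$. Here $c_*$ is a small universal constant.

**Lemma 4.2.** *For each $n$, each $s\le s_n$ and each small $q$, there is $\phi\in W^{1,7/4}(D_2)$ of finite $\bar g$-energy with*
$$\begin{aligned}&\mathcal D_{\bar g,D_2}(\phi)-2\Lambda_u(\phi)+\mathcal D_{g_0}(\chi u)+c\langle\phi\rangle^2+\tfrac12\int_{D_{1/2}}P(\cdot,s)\phi^2dv_{g(s)}+J_q(\phi)\\&\qquad\le C_n\left(s^{4/5}\mathcal D_{\bar g,D_1}(\phi)+s^n\|\phi\|_3^2\right).\end{aligned}\tag{4.2}$$
*The constants do not depend on $o$ or on the window.*

*Proof.* We work on $N_i$ and omit the index where possible.

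*Step 1: the scalar curvature of $\bar g$.* Put $\pi=\dot g-(\operatorname{tr}\dot g)g=2Rg-2\mathrm{Ric}$, so that $\operatorname{div}\pi=\nabla R$. Expand $\bar g$ about the time slice through a given point. With all tensors evaluated at time $\tau$, this gives
$$R_{\bar g}=R+\langle\pi,\nabla^2\tau\rangle+2\langle\nabla R,\nabla\tau\rangle+\dot\pi(\nabla\tau,\nabla\tau)+O(|\mathrm{Ric}|^2|\nabla\tau|^2).$$
In terms of $X=\pi(\nabla\tau)$,
$$R_{\bar g}=R+\operatorname{div}_{\bar g}X+\langle\nabla R,\nabla\tau\rangle+O(|\mathrm{Ric}|^2|\nabla\tau|^2).$$
By (3.2), $|\nabla\tau|\le C\tau^{9/10}$. By Lemma 3.2, the last two terms are at most $C_n\tau^{3/10}P$ in absolute value, and $|X|^2\le C\tau^{4/5}P$. Integration by parts gives, for small $s$ and every $\phi$,
$$\int R_{\bar g}\phi^2dv_{\bar g}\ge\tfrac12\int_{D_{1/2}}P\phi^2dv_{g(s)}-C_n\left(s^{4/5}\mathcal D_{\bar g,D_1}(\phi)+s^n\|\phi\|_3^2\right).\tag{4.3}$$

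*Step 2: comparison.* Write $\mathcal D=\mathcal D_{g_i}$ and $\hat Q=Q_{\bar g_i+q}$. For large $i$, the support of $V=V_i$ misses $D_3$. Proposition 2.1, applied to the perturbed conformal class on $M_i$, gives $v>0$ with
$$\hat Q(v)\le I:=\int Vv^2.$$
Normalize $\int Vv=1$, and let $u_i=G_i(Vv)$ be the Green potential. It is harmonic on $D_3$ and converges uniformly there to $u$.

By (3.1) and Lemma 4.1, $\int Vu_i^2\le(1+\epsilon_i)\mathcal D(u_i)$, where $0\le\epsilon_i=o(\mu_i^2)$. Since $\mathcal D(u_i)=\int Vvu_i$, Cauchy–Schwarz gives $\mathcal D(u_i)\le(1+\epsilon_i)I$. Put $z=v-u_i$. Then $\mathcal D(v)=\mathcal D(z)+2I-\mathcal D(u_i)$, so
$$\hat Q(v)-\mathcal D(v)+\mathcal D(z)\le\epsilon_iI.\tag{4.4}$$

Hölder's inequality and (3.5) give
$$I^4\le\|V\|_4^2\,\|v\|^6_{L^4(\operatorname{supp}V)}\le O(\mu_i^{-2})\left(I+\mathcal D_{N\setminus D_2}(z)\right)^3.$$
Hence $I\le O(\mu_i^{-2})+\mathcal D_{N\setminus D_2}(z)$.

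Put $\phi_i=z+\chi u_i$. It equals $v$ on $D_1$ and $z$ outside $D_2$. So (4.4) becomes
$$\hat Q(\phi_i)-2\mathcal D(\phi_i,\chi u_i)+\mathcal D(\chi u_i)\le o(1)\left(1+\mathcal D_{N\setminus D_2}(\phi_i)\right).$$
By (4.3) and (3.5), $\phi_i$ satisfies the analogue of (4.2) on $N_i$, up to $o(1)$.

*Step 3: the limit.* By (3.4), this inequality bounds $\mathcal D_{\bar g_i,D_2}(\phi_i)$ and $\|\phi_i\|_{W^{1,7/4}(D_2)}$. Pass to a limit $\phi$, weak in $W^{1,7/4}$ and strong in $L^3$.

The matrices $A_i=\bar g_i^{-1}\sqrt{\det\bar g_i}$ converge in $L^{10}$ to the corresponding matrix $A$. Therefore $A_i^{1/2}\partial\phi_i\rightharpoonup A^{1/2}\partial\phi$ in $L^2$. The same holds for $u_i$ with the unperturbed metrics. After all terms are moved to the left, the part quadratic in $\partial\phi_i$ is positive definite, and hence lower semicontinuous. The other terms converge. ∎

## 5. Proof of Theorem 3.1

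We show that every limit flow from §4 is smooth up to $t=0$, with $R=W=0$ there. Fix a good point $o$. All estimates below are local in $D_4\setminus\{o\}$. Their constants depend on the distances to $o$ and to $\partial D_4$, but not on the limit flow.

**Step 1: Hölder continuity.** Apply Lemma 4.2 with $q=0$ in the window of scale $r$ at $y$. By homogeneity, assume $u(y)=1$. Let $\omega=\operatorname{osc}_{D_3(y,r)}u$ and $w=\phi-\chi$. The first three terms of (4.2) equal
$$\mathcal D_{\bar g,D_2}(w)-2\Lambda_{u-1}(w)+\mathcal D_{g_0}(\chi(u-1)).$$
The last term is at most $C\omega^2$. Since $\bar g=g_0$ on the support of $\nabla\chi$, Caccioppoli's inequality gives
$$|\Lambda_{u-1}(w)|\le C\omega\left(\mathcal D_{\bar g,D_2}(w)^{1/2}+\|w\|_3\right).$$
Also $\nabla w=\nabla\phi$ on $D_1$, and $\langle w\rangle=\langle\phi\rangle$. So (3.4) and (4.2) yield
$$\|w\|_3^2+\int_{D_{1/2}}P(1+w)^2dv_{g(s)}\le C_n(\omega^2+s^n).$$
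As $P\le C_n/s$, it follows that $\int_{D_{1/2}}P\,dv_{g(s)}\le C_ns^{-1}(\omega^2+s^n)$.

By Lemma 3.2, $P$ is comparable to $P(y,s)$ on the $g(s)$-ball of radius $s^{3/5}$. This ball has volume at least $cs^3$. Returning to the original scale and using (3.6), we get
$$R(y,sr^2)\le C_nr^{-2}s^{-4}(r^{2\alpha}+s^n).$$
Take $s=r^{2/n}$ with $n$ large. Then $R\le C_\delta t^{\alpha-1-\delta}$ for every $\delta>0$. Lemma 3.2 and integration in time give
$$|g(t)-g_0|+\sqrt t\,|\partial g(t)|\le C_\delta t^{\alpha/2-\delta}.$$

Thus $g_0$ is Hölder continuous, and $u$ is $C^1$ by Schauder theory. We may now repeat the argument with $\alpha=1$. The result is
$$P\le C_\delta t^{-\delta},\qquad|g(t)-g_0|+\sqrt t\,|\partial g(t)|\le Ct^{1/3}.\tag{5.1}$$

**Step 2: $u^2g_0$ is Ricci-flat.** Use Lemma 4.2 in a window of fixed small scale, and put $z=\phi-\chi u$. By (5.1), $|\bar g-g_0|\le Cs^{1/3}$. So (4.2) gives
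$$c\|z\|_{H^1(D_2)}^2+\tfrac12\int_{D_{1/2}}P(u+z)^2dv_{g(s)}+J_q(u+z)\le Cs^{1/3}.\tag{5.2}$$

With $q=0$, this and (5.1) give $\int P\le C_\delta s^{1/3-\delta}$, and then $\int P^3\le Cs^{1/4}$. By Lemma 3.2, $\|\nabla\mathrm{Ric}(t)\|_6\le Ct^{-1+1/24}$. This is integrable in $t$, so $g(t)\to g_0$ in $W^{1,6}$. Consequently $u\in W^{2,6}$.

After one integration by parts, $J_q$ is a bounded quadratic form on $H^1$ that depends smoothly on $g(s)$ and $q$ in $W^{1,6}$. Fix $q$. Then $aq$ is small whenever $|a|$ is small, uniformly in $s$. Let $j_s=\frac d{da}\big|_{a=0}J_{aq}(u)$. We have
$$J_{aq}(u+z)\ge aj_s-Ca^2-C|a|\left(\|z\|_{H^1}+\|z\|_{H^1}^2\right).$$
So (5.2) gives $aj_s\le Ca^2+Cs^{1/3}$. Letting $s\to0$ and then $a\to0^\pm$ shows that $j_0=0$.

Now $j_0$ is the first variation of total scalar curvature at $u^2g_0$ in the direction $u^2q$. Therefore $u^2g_0$ is weakly Ricci-flat.

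Choose harmonic coordinates $\xi\in W^{2,6}\subset C^{1,1/3}$ for $\gamma=u^2g_0$. In them, $\gamma\in W^{1,6}$ solves $\partial_a(\gamma^{ab}\partial_b\gamma)=\partial\gamma*\partial\gamma$. Elliptic bootstrapping makes $\gamma$ smooth, with uniform bounds. The function $u^{-1}$ is $\gamma$-harmonic, so $g_0$ is also smooth in these coordinates.

**Step 3: smoothness of the flow at $t=0$.** As in [DSS], we evolve the coordinates by the heat equation. Let $\xi_t$ be the mollification of $\xi$ at scale $\sqrt t$. By (5.1), $|\square\xi_t|\le Ct^{-1/3}$.

On a small ball, solve $\square w=-\square\xi_t$ with zero initial and boundary data, taking a limit of solutions that start at positive times. The maximum principle gives $|w|\le Ct^{2/3}$. Interior estimates at scale $\sqrt t$ give $|\partial w|\le Ct^{1/6}$. Thus $\Xi_t=\xi_t+w$ solves the heat equation and tends to $\xi$ in $C^1$.

For small $t$, the metrics $\tilde g=(\Xi_t)_*g(t)$ solve the Ricci–DeTurck equation
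$$\partial_t\tilde g=\tilde g^{ab}\partial_a\partial_b\tilde g+\tilde g^{-1}*\tilde g^{-1}*\partial\tilde g*\partial\tilde g .$$
They satisfy $|\partial^k\tilde g|\le C_kt^{-k/2}$ and converge uniformly, at rate $t^{1/6}$, to the smooth metric $\xi_*g_0$.

Let $\gamma_n$ be the Taylor polynomial of order $n$ in $t$ of the formal solution with this initial value. For small $t$, the function $f=|\tilde g-\gamma_n|^2$ satisfies
$$(\partial_t-\tilde g^{ab}\partial_a\partial_b)f\le C_n(f+t^{2n}).$$
Comparison with the barrier $C_n'\exp(C_nt)(t+c_n|y-y_0|^2)^{2n+1}$ gives $|\tilde g-\gamma_n|\le C_nt^n$ in the interior. Interpolation with the derivative bounds shows that all derivatives of $\tilde g$ stay bounded. Hence $|\nabla^k\mathrm{Rm}|\le C_k$ for $0<t\le1$, and $g(t)\to g_0$ smoothly.

**Step 4: conformal flatness.** Since good points are dense, $g_0$ is smooth on all of $D_4$. It is scalar-flat because $\int P^3\to0$.

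Take two good points, with Green functions $u_1,u_2$. Both metrics $u_j^2g_0$ are Ricci-flat away from the poles. The ratio $u_2/u_1$ is nonconstant, by the flux condition. It is harmonic for the analytic metric $u_1^2g_0$, so its gradient is nonzero on a dense set.

We now use Brinkmann's argument [Br]. Both metrics have divergence-free Weyl tensor, so the conformal transformation law gives $W(\nabla(u_2/u_1),\cdot,\cdot,\cdot)=0$. In dimension four, $W_{iabc}W_j{}^{abc}=\frac14|W|^2g_{ij}$. Therefore $W(g_0)=0$.

**Conclusion.** Choose $o\in D_3\setminus D_2$. At the centre of every limit flow, we have proved $|\nabla^k\mathrm{Rm}|\le C_k$ and $|W|+|R|\le Ct$, with universal constants. Take $C_0$ strictly larger than these constants for $k\le4$, and large enough for the injectivity bound of Lemma 3.3. Convergence is smooth for $t\in[\theta,1]$, so Theorem 3.1 follows by contradiction. ∎

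## 6. Smoothing the whole manifold

We use two known facts.

**(H)** (Hochard and Shi; see [LTo, Proposition 4.2].) If a possibly incomplete four-manifold has $|\mathrm{Rm}|\le r^{-2}$, it carries a Ricci flow on $[0,cr^2]$ with $|\mathrm{Rm}|\le Cr^{-2}$. Its initial metric agrees with the given metric at every point whose $r$-ball is relatively compact.

**(C)** (Chen [Ch, Theorem 3.1], with the shrinking balls lemma [ST, Corollary 3.3].) Suppose a smooth Ricci flow has $|\mathrm{Rm}|\le1/t$, the ball $B_{g(0)}(x,r)$ is relatively compact, and $|\mathrm{Rm}|\le r^{-2}$ on it at time $0$. Then $|\mathrm{Rm}|(x,t)\le Cr^{-2}$ for all $t$.

We build a flow on shrinking domains, in the manner of Hochard and Simon–Topping. Fix a universal $\eta'\ll\eta$, and then a large universal $L$. The parameter $\theta$ is chosen last. We always take $Y$ so close to $Y_*$ that Theorem 3.1 applies with $c\theta$ in place of $\theta$.

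Start Shi's flow on $N$, and choose $t_0>0$ with $t|\mathrm{Rm}|<\eta'$ on $[0,t_0]$. Put $t_k=2^kt_0$, $r_k=\sqrt{t_k}$, and $\Omega_k=N$ for $k\le0$.

Suppose the flow is defined on $\Omega_k\times[0,t_k]$ with $|\mathrm{Rm}|\le\eta/t$. Measuring distance by $g(t_k)$-lengths of paths in $\Omega_k$, set
$$Z_k=\{x\in\Omega_k:\ t_k|\mathrm{Rm}|(x,t_k)\ge\eta',\ \operatorname{dist}(x,\partial\Omega_k)\ge Lr_k\},$$
$$\Omega_{k+1}=\{x\in\Omega_k:\ \operatorname{dist}(x,Z_k\cup\partial\Omega_k)>3Lr_k\}.$$
On the $Lr_k$-neighbourhood of $\Omega_{k+1}$ we have $|\mathrm{Rm}|<\eta'/t_k$. By (H), the flow extends to $\Omega_{k+1}\times[0,t_{k+1}]$ with $|\mathrm{Rm}|\le\eta/t$. Every point of $\Omega_{k+1}$ is the centre of a window of scale $r_k$. Let $Z=\bigcup Z_k$.

**Lemma 6.1.** *If $Z=\emptyset$ and $\theta$ is small, then $M$ is diffeomorphic to $S^4$.*

*Proof.* The flow exists on $N\times[0,\infty)$. Consider a large coordinate sphere $S_a=\{|x|=a\}$. By (C) and Shi's estimates, near $S_a$ we have $|\mathrm{Rm}|+\sqrt t\,|\nabla\mathrm{Rm}|\le Ca^{-2}$ for $t\le a^2$. So for a small universal $\delta$, at time $\delta a^2$ the sphere $S_a$ has diameter at most $4a$ and principal curvatures at least $1/(2a)$.

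Apply Theorem 3.1 at all points, with $r=a\sqrt{\delta/\theta}$. The metric $g(\delta a^2)$ then has bounded geometry at the scale $r\gg a$. In a normal coordinate chart, $S_a$ is therefore a closed embedded hypersurface with positive Euclidean principal curvatures. It bounds a smooth convex ball, which must be its compact side in $N$.

The other side, together with $p$, is a coordinate ball in $M$. By Cerf's theorem [Ce], $M$ is diffeomorphic to $S^4$. ∎

Assume from now on that $Z\neq\emptyset$.

**Lemma 6.2.** *There is a universal $A$ such that, for small $\theta$, there are a complete metric $h$ on $N$ and a positive function of the form*
$$d(x)=\min_{z\in Z}\left(\operatorname{dist}_h(x,z)+\rho(z)\right)$$
*with the following properties. All curvatures refer to $h$.*

1. *$d^2|\mathrm{Rm}|+d^3|\nabla\mathrm{Rm}|\le A$, $\operatorname{inj}\ge d/A$, and $d^2(|W|+|R|)\le A\theta$.*
2. *Every $z\in Z$ lies within $d^{-2}h$-distance $A$ of a point where $d^2|\mathrm{Rm}|\ge1/A$.*
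3. *Outside a compact set, $|h-\delta|\le A\theta$ and $|x|/A\le d\le A|x|$.*

*Proof.* Let $k(x)=\sup\{k:x\in\Omega_k\}$ and $\rho(x)=r_{k(x)}$. These are finite. Indeed, if $k(x)=\infty$, then (3.2) shows that the sets $\Omega_k$ contain $g$-balls about $x$ with radii tending to infinity. Since the $\Omega_k$ decrease, this would force $Z=\emptyset$.

*The metric.* If $k(x)=k$, the definition of the $\Omega_j$ and (3.2) give $|k(\cdot)-k|\le1$ on $B_{g(t_{k-1})}(x,r_k)$. The metrics $g(t_j)$ for neighbouring $j$ have bounded geometry at scale $r_k$ and are comparable with all derivatives. A partition of unity therefore gives a smooth function $\varrho$ with $c\rho\le\varrho\le C\rho$ and $|\nabla^j\varrho|\le C\rho^{1-j}$ for $j\le3$. Define
$$h(x)=g\big(x,\theta\varrho(x)^2\big).$$
Apply Theorem 3.1 at scale $r_{k-2}$ on the ball above. After rescaling by $\rho(x)$, the metric $h$ is $C\theta$-close in $C^3$ to the time slice $g(\theta\rho(x)^2)$. This proves (1) with $\rho$ in place of $d$.

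*Comparison of $d$ and $\rho$.* Since $\varrho$ is $C$-Lipschitz for $h$, we have $\rho\le Cd$. Conversely, a point with $k(x)=k$ can be joined by a path of $h$-length at most $CLr_k$ either to $Z_k$ or to a point with smaller $k(\cdot)$. Summing a geometric series gives $d\le CL\rho$.

*Curvature near $Z$.* Let $z\in Z_k$ and $B=B_{g(t_k)}(z,Lr_k/2)$. Every point of $B$ has $k(\cdot)=k$ and is the centre of a window of scale $r_k$. By Theorem 3.1, $g(\theta t_k)$ and $g(t_k)$ are comparable on $B$, with a constant independent of $L$ and $\theta$.

Suppose $|\mathrm{Rm}|\le(Lr_k)^{-2}$ on $B$ at time $\theta t_k$. Applying (C) from that time would give $t_k|\mathrm{Rm}|(z,t_k)\le CL^{-2}<\eta'$, which is false. So the curvature exceeds $(Lr_k)^{-2}$ somewhere in $B$ at time $\theta t_k$. This proves (2) for small $\theta$.

*The end.* Choose $a_0$ so that $g$ is nearly Euclidean with $|\mathrm{Rm}|\le|x|^{-2}$ on $|x|\ge a_0$. Put $a_{k+1}=a_k+10Lr_k$. If $\{|x|>a_k\}\subset\Omega_k$, then (C) gives $|\mathrm{Rm}|\le C(|x|-a_k)^{-2}$ there up to time $t_k$. For large $L$, the region $|x|\ge a_k+Lr_k$ therefore misses $Z_k$, and $g(t_k)\ge\delta/4$ on it. Hence $\{|x|>a_{k+1}\}\subset\Omega_{k+1}$.

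Since $a_k\le a_0+25Lr_k$, for large $|x|$ the flow exists up to time $c|x|^2$ with $|\mathrm{Rm}|\le C|x|^{-2}$. In particular $\rho\ge c|x|$.

By (3.2), we then have $h\le C(1+\varrho/|x|)^{2\kappa}g$, and so $|\nabla\varrho|_g\le C(1+\varrho/|x|)^\kappa$. Integrating along rays gives $\varrho\le C|x|$ for large $|x|$. Thus $|h-g|\le C\theta$ there. This proves (3) and completeness. The closed sets $Z_k$ form a locally finite family, so the minimum defining $d$ is attained. ∎

## 7. The Gauss–Bonnet argument

We show that the conclusion of Lemma 6.2 is impossible when $b_1(M)=0$ and $\theta$ is small. Together with Lemma 6.1, this proves Theorem A.

Let $\hat d$, $\hat B$ and $\hat\mu$ denote distance, balls and volume for the complete metric $d^{-2}h$. The function $\log d$ is $1$-Lipschitz for $\hat d$. For compactly supported Lipschitz $\psi$, put
$$\nu(\psi)=-\int\langle\nabla d^{-2},\nabla\psi\rangle\,dv_h .$$
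Thus $\nu=\Delta d^{-2}$ as a distribution. These objects are invariant under rescaling.

Consider a sequence with $\theta_j\to0$ and base points $x_j$, rescaled so that $d(x_j)=1$. By (1), a subsequence converges in $C^{2,\alpha}$ on bounded $\hat d$-balls, with $d$ converging locally uniformly. In the limit, $d^{-2}h$ is complete.

**Flat limits.** Suppose the limit metric is flat. By (2), $Z$ leaves every bounded $\hat d$-ball. So from each point $x$ of the limit there is a half-open geodesic $\gamma$ along which $d$ decreases to $0$ at unit speed. In particular, $|\nabla d|=1$ almost everywhere.

Develop a neighbourhood of $\gamma$ into $\mathbb R^4$. For $s<d(x)$, the function $d(\gamma(s))+|\cdot-\gamma(s)|$ is an upper barrier for $d$ at $x$. Letting $s\to d(x)$ gives $\Delta d\le3/d$ in the barrier sense. Hence $\nu\ge0$.

If $\nu=0$, then $d$ is smooth and $\Delta(d^2/2)=4$. Bochner's formula gives $|\nabla^2(d^2/2)|^2=4$, so $\nabla^2(d^2/2)=h$. The limit is then a cone $(\mathbb R^4\setminus\{0\})/\Gamma$ with $d=|y|$.

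**Necks.** Call $x$ a *$\beta$-neck* if there is an embedding of some annulus $\{\beta\le|y|\le1/\beta\}/\Gamma$, with $x$ on $|y|=1$, such that

- $d(x)^{-2}h$ is $\beta$-close to the flat metric in $C^2$, and
- $\big|\log\big(d/(d(x)|y|)\big)\big|\le\beta$.

Let $\Sigma_x$ be the image of $|y|=1$.

Necks exist when $\theta$ is small in terms of $\beta$. Indeed, by (3), limits based at sufficiently distant points are flat. So $Z$ is bounded, by (2). Then $d/|x|=1+O(\theta)$ far out, and sufficiently distant points are $\beta$-necks.

For $T\ge1$ define
$$\psi_x(y)=\frac{(T-\hat d(x,y))_+}{\int(T-\hat d(x',y))_+\,d\hat\mu(x')},\qquad\text{so that}\quad\int\psi_x(y)\,d\hat\mu(x)=1 .$$

**Lemma 7.1.** *Given $\beta$, there are $T$ and $c_\beta>0$ such that, for small $\theta$, every point $x$ that is not a $\beta$-neck satisfies*
$$\nu(\psi_x)+c_\beta^{-1}\int_{\hat B(x,1/c_\beta)}|\mathrm{Rm}|^2dv_h\ge c_\beta.\tag{7.1}$$

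*Proof.* There is $T$ such that $\nu(\hat B(x,T))>0$ in every flat limit of points that are not $\beta$-necks. Otherwise a diagonal argument would give such a limit with $\nu=0$. That limit would be a cone, so the approximating points would be $\beta$-necks.

Fix this $T$. Suppose (7.1) fails along a sequence with $c_\beta\to0$ and $\theta\to0$. Since $|\nu(\psi_x)|\le C(T)$, the limit is flat. The gradients $\nabla d$ converge strongly in $L^2_{\rm loc}$, because they converge weakly, have length at most one, and have a limit of length one. Hence $\nu(\psi_x)$ converges, and its limit is nonpositive. This contradicts the choice of $T$. ∎

**An innermost neck.** Since $b_1(M)=0$, each $\Sigma_x$ separates $M$. Let $X_x$ be the compact side not containing $p$. Choose a $\beta$-neck $x$ for which $\hat\mu(X_x)$ is sufficiently close to its infimum, and write $X=X_x$ and $\Sigma=\Sigma_x$.

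Every $\beta$-neck in $X$ lies within $\hat d$-distance $10$ of $\Sigma$. Otherwise its cross-section and a unit collar would lie in $X$. Its compact side would then be contained in $X$ and would omit half of that collar. By (1), this half has a definite $\hat\mu$-volume, contradicting the choice of $x$.

Let $T'=T+1/c_\beta+10$ and $X^-=\{x'\in X:\hat d(x',\Sigma)>T'\}$. Integrate (7.1) over $X^-$ with respect to $\hat\mu$. The function $\int_{X^-}\psi_{x'}\,d\hat\mu(x')$ has bounded $\hat d$-Lipschitz constant. It is locally constant outside the $2T'$-neighbourhood of $\Sigma$, and that neighbourhood has bounded $\hat\mu$-volume. We obtain
$$\hat\mu(X)\le C_\beta\Big(1+\int_X|\mathrm{Rm}|^2dv_h\Big).\tag{7.2}$$

The hypersurface $\Sigma$ is a rational homology sphere, so Mayer–Vietoris gives $b_1(X)=0$. Since $X$ is oriented with connected boundary, duality gives $b_3(X)=0$. Hence $\chi(X)\ge1$.

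The Chern–Gauss–Bonnet formula reads
$$8\pi^2\chi(X)=\int_X\Big(\tfrac14|W|^2+\tfrac1{24}R^2-\tfrac12|E|^2\Big)dv_h\pm\frac{8\pi^2}{|\Gamma|}+O(\beta).$$
The sign is $+$ if $X$ lies on the side $|y|<1$ of the neck, and $-$ otherwise. Since $|\mathrm{Rm}|^2=|W|^2+2|E|^2+R^2/6$, property (1) bounds the integrand above by $-\frac14|\mathrm{Rm}|^2+C\theta^2d^{-4}$. By (7.2), for $\theta$ small in terms of $\beta$,
$$\frac18\int_X|\mathrm{Rm}|^2dv_h+8\pi^2\Big(1\mp\frac1{|\Gamma|}\Big)\le C\beta+C_\beta\theta^2.\tag{7.3}$$

If $X$ lies on the side $|y|>1$, the left side of (7.3) is at least $8\pi^2$.

Otherwise $X$ contains the half-neck $\beta\le|y|\le1$. The minimum of $d$ on $X$ is then attained at an interior point $z$ with $\hat d(z,\Sigma)\ge\log(1/\beta)-1$. Every local minimum of $d$ belongs to $Z$. For small $\beta$, properties (1) and (2) therefore give $\int_X|\mathrm{Rm}|^2\ge c$, with $c$ depending only on $A$.

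In both cases the left side of (7.3) has a positive universal lower bound. Choosing first $\beta$ and then $\theta$ small gives a contradiction.

Thus $Z=\emptyset$ whenever $b_1(M)=0$ and $Y$ is sufficiently close to $Y_*$. By Lemma 6.1, $M$ is diffeomorphic to $S^4$. This proves Theorem A. ∎
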